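# The zig-zag process needs no refreshment: dimension-free convergence and large deviations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the canonical zig-zag process, with no velocity refreshment, converges in $L^2$ at a rate independent of the dimension for every strongly convex potential with bounded Hessian. This gives a dimension-free Bernstein inequality for its time averages. We also prove the full large deviation principle for the empirical measure in every dimension, without convexity, which Bierkens, Nyquist and Schlottke left open for $d>1$.

## 1. Introduction

Let $\pi\propto e^{-U}$ be a probability density on $\mathbb R^d$, with $U\in C^2$. The zig-zag process [2] is the Markov process $Z_t=(X_t,V_t)$ on $\mathbb R^d\times\{\pm1\}^d$ in which $\dot X_t=V_t$ and the $j$-th velocity changes sign at rate
$$\lambda_j(x,v)=(v_j\partial_jU(x))_++\gamma .$$
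The constant $\gamma\ge0$ is the refreshment rate, and $\gamma=0$ gives the *canonical* process, the usual choice in practice. The measure $\mu=\pi\otimes\mathrm{Unif}\{\pm1\}^d$ is invariant. Write $P_t$ for the semigroup, $L=L_\gamma$ for the generator, and $\eta_t=t^{-1}\int_0^t\delta_{Z_r}dr$ for the empirical measure.

Bierkens, Nyquist and Schlottke [5] asked how fast $\eta_t$ converges to $\mu$, and whether refreshment helps. On the circle they found that refreshment only lowers the large deviation rate. For sampling, these questions matter most in high dimension.

### Previous results

*Without refreshment.* Bierkens, Roberts and Zitt [6] proved exponential ergodicity in every dimension, with no control of the rate. Quantitative results cover $d=1$, and hence product targets [7], and scaling limits for special Gaussian targets [3, 4]. I know of no earlier bound, even polynomial in $d$, for general strongly log-concave targets.

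*With refreshment.* Explicit rates were obtained by Andrieu, Durmus, Nüsken and Roussel [1], Lu and Wang [14], Eberle, Guillin, Hahn, Lörler and Michel [10], and Lu and Luo [13]. Under (1.1) below, with Gaussian velocities and tuned refreshment, the rate is of order $\sqrt{m/\kappa}$ [14]. All these bounds degenerate as the refreshment is removed. The authors of [10] note that it is essential to their approach.

*Large deviations.* The large deviation principle (LDP) was proved for $d=1$ in [5]. The recent preprint [18] gives the upper bound in general dimension and the lower bound for $d=1$.

### New results

Our main assumption is
$$mI\le\nabla^2U\le MI,\qquad m>0,\qquad\kappa=M/m. \tag{1.1}$$

**Theorem 1.** *There is a universal $c>0$ such that, for every $d$, every $U$ satisfying (1.1), every $\gamma\in[0,\sqrt M]$ and every $f\in L^2(\mu)$,*
$$\|P_tf-\mu f\|_{L^2(\mu)}\le e^{\pi/2-\lambda_*t}\,\|f-\mu f\|_{L^2(\mu)},\qquad\lambda_*=c\sqrt m\,\kappa^{-10}.$$

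The case of interest is $\gamma=0$. In stationarity the canonical process makes on average at most $d\sqrt M/2$ flips per unit time. So for fixed $\kappa$ it decorrelates every observable after $O(d)$ flips, as it does for a product target. The exponent $10$ is surely not optimal.

**Theorem 2.** *Let $d\ge1$ and $\gamma\ge0$. Assume that $U\to\infty$ and $(1+\|\nabla^2U\|)/|\nabla U|\to0$ as $|x|\to\infty$, and that $\mu$ is ergodic. Then, from every starting point, $\eta_t$ satisfies the LDP in the weak topology, with speed $t$ and good rate function*
$$I(\nu)=-\inf_g\int\frac{Lg}{g}\,d\nu .$$
*The infimum is over $g$ in the domain of the extended generator with $g,Lg\in C_b$ and $\inf g>0$.*

Under these growth conditions, ergodicity holds whenever $U\in C^3$ has a nondegenerate local minimum [6, Theorem 1]. It also holds in the setting of Theorem 1.

**Theorem 3.** *In the setting of Theorem 1, let $\mu F=0$, $|F|\le B$ and $\mu(F^2)\le\sigma^2$. Then, with universal constants, for all $r,t>0$,*
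$$\mathbb P_{\nu_0}\big(|\eta_t(F)|\ge r\big)\le C\Big\|\frac{d\nu_0}{d\mu}\Big\|_{L^2(\mu)}\exp\Big(-\frac{c\lambda_*tr^2}{\sigma^2+Br}\Big).$$
*Moreover, $I(\nu)\ge c\lambda_*\int(\sqrt{d\nu}-\sqrt{d\mu})^2$ for every probability measure $\nu$.*

### Idea of the proof of Theorem 1

The canonical process damps dependence on $v_j$ at rate $|\partial_jU|$, which vanishes on a hypersurface. A trajectory can travel along this hypersurface, and in high dimension a typical point is close to many of them.

However, suppose a set $R$ of coordinates stays near these hypersurfaces while the other velocities are randomized. Then $\sum_{j\in R}v_j\partial_jU$ increases at mean speed $v_R\cdot\nabla^2U\,v_R\ge m|R|$. We turn this into a positive commutator estimate of Morawetz type. To avoid factors of $d$, we count a coordinate only to the extent that the function varies in that coordinate inside a small cube.

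The estimate produces second-order errors, which a tiny refreshment $\gamma$ absorbs. Its conclusion is that this refreshment accounts for only a fraction $O_\kappa(\gamma^{1/7})$ of the dissipation. We can therefore halve $\gamma$ repeatedly at a summable cost. The use of twisted energies and short-time regularization follows the general pattern of hypocoercivity [16].

## 2. Preliminaries

In Sections 2–7 we assume (1.1) and rescale space and time so that $M=1$. Thus $m=1/\kappa$ and $\gamma\le1$, and we must prove the rate $cm^{21/2}$. The constants $c,C$ and those implied by $\lesssim$ and $\asymp$ are universal. Put
$$y=\nabla U,\qquad H=\nabla^2U,\qquad D_jf=\tfrac12\big(f|_{v_j=1}-f|_{v_j=-1}\big).$$
On $L^2(\mu)$, multiplication by $v_j$ equals $D_j+D_j^*$, and
$$L=v\cdot\nabla-2\sum_j\lambda_j(x,v)v_jD_j,\qquad L^*=-v\cdot\nabla-2\sum_j\lambda_j(x,-v)v_jD_j .$$
So $L^*$ is conjugate to $L$ under $v\mapsto-v$, and $L_\gamma=L_0-2\gamma D^*D$, where $D=(D_j)_j$. Define
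$$\mathcal N(f)=\int|Df|^2d\mu,\qquad\mathcal D(f)=\sum_j\int(|y_j|+2\gamma)|D_jf|^2d\mu .$$

Call $f$ *regular* if it is Lipschitz with compact support. By finite speed of propagation, Duhamel's formula and Gronwall's lemma, $P_tf$ is then regular and locally Lipschitz in $(t,x)$, and it solves $\partial_tf=Lf$ a.e. Regular functions therefore form a core. Our energy computations use only first derivatives and hold for a.e. $t$.

If $g_t$ has this regularity, $\partial_tg=Lg+R$, and $w$ is locally Lipschitz, then
$$\frac d{dt}\int g^2w\,d\mu=\int\Big(g^2L^*w-4w\sum_j\lambda_j(D_jg)^2+2wgR\Big)d\mu. \tag{2.1}$$
The same identity holds if the terms of one coordinate are omitted from $L$. In particular $\frac d{dt}\|P_tf\|^2=-2\mathcal D(P_tf)$.

The functions $v_jg^2$ and $2gD_jg$ have the same average over $v_j$. Hence, if $\beta=\beta(x)\in\mathbb R^d$ and $w\ge0$ depends on at most one velocity coordinate,
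$$\Big|\int g^2(v\cdot\beta)\,w\,d\mu\Big|\le\int|\beta|\big(g^2+2|g||Dg|\big)w\,d\mu. \tag{2.2}$$

We use the following known facts.

**(F1)** A log-concave probability density $q$ on an interval of length $s$, with distribution function $F$, satisfies $\min(F,1-F)\le sq$ by unimodality. By Cheeger's inequality, $\operatorname{Var}_q g\le4s^2\int g'^2q$.

**(F2)** (Klartag [12, Theorem 1.1].) Let $p\propto e^{-V}$ on an axis-parallel cube of side $s$, with $V$ convex and $\partial_i^2V\le s^{-2}$ for all $i$. Then every $1$-Lipschitz $\ell$ satisfies $p(|\ell-p\ell|>st)\le Ce^{-ct^2}$.

**(F3)** (Peyre [15].) $W_2(q,r)\le2\|r-q\|_{\dot H^{-1}(q)}$.

**(F4)** (Wei [17, Theorem 1.3].) If $A$ generates a contraction semigroup on a Hilbert space and $\|(i\vartheta-A)f\|\ge\Psi\|f\|$ for all real $\vartheta$ and all $f$ in its domain, then $\|e^{tA}\|\le e^{\pi/2-\Psi t}$.

## 3. An inequality on small cubes

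Let $p$ be $\pi$ conditioned on an axis-parallel cube of side $s$. Let $E_i$ be conditional expectation under $p$ given the coordinates other than $x_i$, and let $Q_i=1-E_i$.

**Lemma 4.** *If $s\le c$, then for every $1$-Lipschitz $\ell$ and every $g\in L^2(p)$,*
$$\int(\ell-p\ell)^2g^2\,dp\lesssim s^2\Big(\|g\|_{L^2(p)}^2+\sum_i\|Q_ig\|_{L^2(p)}^2\Big).$$

*Proof.* Rescale to $[0,1]^d$, so that $p\propto e^{-V}$ with $0\le\nabla^2V\le\theta:=s^2$. Replacing $g$ by $|g|$ and approximating, we may assume that $g$ is positive and continuous and that $\nu=g^2p$ is a probability measure. By (F2), it suffices to couple $X\sim\nu$ and $Y\sim p$ so that
$$\mathbb E|X-Y|^2\lesssim\sum_i\|Q_ig\|^2. \tag{3.1}$$

*A one-dimensional bound.* Write $\mathsf h^2(r,q)=\int(\sqrt r-\sqrt q)^2$. For densities on $[0,1]$ with $q$ positive and log-concave,
$$W_2^2(r,q)\lesssim\mathsf h^2(r,q). \tag{3.2}$$
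Indeed, let $\rho=r/q$, $a=\int(\rho-4)_+q$ and $r'=(\min(\rho,4)+a)q$. Then $W_2^2(r,r')\le a\le4\mathsf h^2$ and $\chi^2(r'|q)\le9\mathsf h^2$. By (F1) and (F3), $W_2^2(r',q)\lesssim\chi^2(r'|q)$.

*The coupling.* As in [12], we use the Knothe coupling: given the earlier coordinates, $X_i$ and $Y_i$ are coupled monotonically. Then $X_{\le i}$ and $Y_{\le i}$ determine each other. Fix $i$, and condition all expectations on $X_{<i}$ until the last step.

Let $r$ and $q=e^{-W}$ be the conditional densities of $X_i$ and $Y_i$. Then $W'(Y_i)=\mathbb E[\partial_iV(Y)\mid Y_{\le i}]$. Also $0\le W''\le\theta$, by Prékopa's theorem and direct differentiation. Let $\nu_X$ and $p_X$ be the densities of the $i$-th coordinate under $\nu$ and $p$, given that the other coordinates equal $X_{-i}$. Set
$$h=\mathsf h(r,q),\qquad k^2=\mathbb E\,\mathsf h^2(\nu_X,p_X),\qquad e(t)=\partial_iV(t,X_{-i})-W'(t).$$
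Decompose $e(X_i)=\delta_i+\zeta$, where
$$\delta_i=\partial_iV(X)-\partial_iV(Y)+W'(Y_i)-W'(X_i),\qquad\zeta=\partial_iV(Y)-W'(Y_i).$$
We have $\mathbb E[\zeta\mid X_{\le i}]=0$, and $\mathbb E[\exp(3|\zeta|)\mid X_{\le i}]\lesssim1$ by (F2). Put $\Delta^2=\mathbb E\delta_i^2$. We claim that
$$h^2\lesssim k^2+\Delta^2. \tag{3.3}$$

Let $u$ be $(\sqrt r-\sqrt q)/(\sqrt r+\sqrt q)$ minus its $q$-mean. Then $|u|\le2$, $\int ur=h^2$ and $\int u^2(r+q)\lesssim h^2$.

Let $\psi(t)=-q(t)^{-1}\int_0^tuq$. It vanishes at $0$ and $1$ and solves $-\psi'+W'\psi=u$. By (F1), $|\psi|\le2$. Testing the equation against a primitive of $\psi$ and using (F1) gives $\int\psi^2q\lesssim h^2$. Since $r\le2q+2(\sqrt r-\sqrt q)^2$, also $\int\psi^2r\lesssim h^2$.

The function $u+e\psi=-\psi'+\psi\,\partial_iV(\cdot,X_{-i})$ has mean zero under $p_X$. Therefore
$$h^2=\mathbb E\int(u+e\psi)(\nu_X-p_X)-\mathbb E[\delta_i\psi(X_i)]. \tag{3.4}$$
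The last term is $O(h\Delta)$. The conditional bound on $\zeta$ gives
$$\mathbb E\int(u+e\psi)^2\nu_X\lesssim h^2+\Delta^2 .$$

The same bound holds for $p_X$. To see this, let $\bar e=\sup|e|\le|\delta_i|+|\zeta|+1$. Since $p_X\le\exp(\bar e)q$,
$$\int(u+e\psi)^2p_X\lesssim(1+\bar e^2)\min\big(1,\exp(\bar e)h^2\big)\lesssim\delta_i^2+\exp(3|\zeta|)h^2,$$
where the last step distinguishes whether $|\delta_i|\ge|\zeta|+1$.

Cauchy–Schwarz in (3.4) now gives $h^2\lesssim k(h+\Delta)+h\Delta$, which proves (3.3).

Finally, remove the conditioning. The mean of $k^2$ is $\int(g-\sqrt{E_ig^2})^2dp\le2\|Q_ig\|^2$. Also $\sum_i\delta_i^2\le4\theta^2|X-Y|^2$. By (3.2) and (3.3),
$$\mathbb E|X-Y|^2\lesssim\sum_i\|Q_ig\|^2+\theta^2\,\mathbb E|X-Y|^2 .$$
For small $\theta$ this is (3.1). ∎

## 4. Differences and random cubes

Let $0<s\le1$. For a coordinate $i$ and $h>0$, write $x'=x+he_i$ and
$$\delta_{ih}f(x,v)=f(x',v)-f(x,v),\qquad\omega_{ih}(x)=\min\big(1,\pi(x')/\pi(x)\big).$$
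For a family $G=(G_{ih})$ of functions, put
$$[G]_s=\sum_i\frac1s\int_0^s\!\!\int G_{ih}\,\omega_{ih}\,d\mu\,dh .$$
We use three quadratic forms, and often omit $s$ and $f$ from the notation:
$$\mathcal M_s(f)=[(\delta_{ih}f)^2]_s,\qquad\mathcal Y_s(f)=[\,|y_i|(\delta_{ih}f)^2]_s,\qquad\mathcal S_s(f)=\sum_j\mathcal M_s(D_jf).$$
By log-concavity, the weight $\pi\omega_{ih}=\min(\pi(x),\pi(x'))$ can only increase when $[x,x']$ is replaced by a subsegment. Splitting a segment at its midpoint therefore gives
$$\mathcal M_{2s}\le4\mathcal M_s. \tag{4.1}$$

### Random cubes

Let $x\sim\pi$, let $\xi$ be independent and uniform on $[0,s]^d$, and let $\bar\pi$ be the law of $a=x-\xi$. Given $a$, the law $p_a$ of $x$ is $\pi$ conditioned on $a+[0,s]^d$. Write $\langle\cdot,\cdot\rangle_a$ for the inner product of $L^2(p_a\otimes\mathrm{Unif})$, and define $E_i,Q_i$ with respect to $p_a$.

Writing a variance as a double integral gives, for bounded $W=W(a,v)$,
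$$\int\langle WQ_if,Q_if\rangle_a\,\bar\pi(da)=\mathbb E_\xi\int_0^{s-\xi_i}\!\!\int W(x-\xi,v)\,(\delta_{ih}f)^2\,k\,d\mu\,dh, \tag{4.2}$$
where
$$k=k(x;\xi_i,h)=\frac{\pi(x+he_i)}{\int_{-\xi_i}^{s-\xi_i}\pi(x+te_i)\,dt}.$$
Since $y$ is $1$-Lipschitz, $|\nabla_x\log k|\le s$. Using $\pi(x+te_i)=\pi(x)e^{-ty_i(x)+O(s^2)}$ and integrating in $\xi_i$, we find for $0<h<s$
$$\mathbb E_\xi\big[k\,1_{h<s-\xi_i}\big]\asymp\frac{\omega_{ih}}s\cdot\frac{1-e^{-|y_i|(s-h)}}{1-e^{-|y_i|s}}. \tag{4.3}$$
The last ratio lies in $[1-h/s,1]$. Together with (4.1), this yields
$$\sum_i\int\|Q_if\|_a^2\,\bar\pi(da)\asymp\mathcal M_s(f). \tag{4.4}$$

### Evolution of differences

If $\partial_tf=Lf$, then $\partial_t\delta_{ih}f=L\delta_{ih}f+R_{ih}$, where
$$R_{ih}=-2\sum_j\big(\lambda_j(x',v)-\lambda_j(x,v)\big)v_jD_jf(x',v).$$

**Lemma 5.** *We have $[R_{ih}^2]_s\lesssim s^2(\mathcal N+\mathcal S_s)$. The same holds if the term $j=i$ is omitted from $R_{ih}$.*

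*Proof.* Along the segment, $\partial_i\lambda_j=v_jH_{ij}1_{v_jy_j>0}$ a.e. Put $q_j=1_{v_jy_j>0}D_jf$. The rows of $H$ have norm at most $1$, so
$$|R_{ih}(x,v)|\le2\int_0^h\big(|(Hq)_i|+|\delta_{i,h-t}Df|\big)(x+te_i,v)\,dt .$$
Square and integrate, using the subsegment property of the weight and $|Hq|\le|Df|$. For the second statement, replace $H$ by $H-\operatorname{diag}H$, whose norm is also at most $1$. ∎

## 5. The positive commutator

Put $\bar y(a)=\int y\,dp_a$. Its Jacobian is the symmetric matrix
$$\bar H(a)=\int H\,dp_a-\operatorname{Cov}_{p_a}(y).$$
By (F2), the covariance is at most $Cs^2I$. So if $s^2\le cm$, then $\frac m2I\le\bar H\le I$.

For $\varepsilon>0$, let $J=J(a)=\{i:|\bar y_i(a)|<\varepsilon\}$ and define
$$\mathcal T(f)=\int\sum_{i\in J}\big\langle v_i(\bar Hv)_i\,Q_if,\,Q_if\big\rangle_a\,\bar\pi(da).$$

**Proposition 6.** *If $s^2\le cm$ and $s\le\varepsilon\le1$, then*
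$$\mathcal T\ge\frac m8\mathcal N-\varepsilon\mathcal M-C\frac{s^2}{\varepsilon^2}(\mathcal N+\mathcal S)-C\frac{\log(2\kappa)}{ms}\mathcal D .$$

*Proof.* **Step 1: an identity in each cube.** Fix $a$. Let $B_i=Q_i$ for $i\in J$ and $B_i=0$ otherwise. These orthogonal projections commute with every $v_j$ and $D_j$. Put
$$u_i=v_iB_if,\qquad w_j=(1-B_j)D_jf .$$
Since $\bar H$ is constant on the cube, the integrand of $\mathcal T$ equals $\sum_{i,j}\bar H_{ij}\langle u_i,v_jf\rangle_a$.

Split $v_jf=u_j+v_j(1-B_j)f$. For $i\ne j$, the identity $v_j=D_j+D_j^*$ gives
$$\langle u_i,v_j(1-B_j)f\rangle_a=\langle u_i,w_j\rangle_a+\langle v_i(1-B_j)B_iD_jf,f\rangle_a=2\langle u_i,w_j\rangle_a+e_{ij},$$
where
$$e_{ij}=1_{i,j\in J}\,\big\langle v_i(E_iE_j-E_jE_i)D_jf,\,f\big\rangle_a .$$
For $i=j$, both $\langle u_i,v_i(1-B_i)f\rangle_a$ and $\langle u_i,w_i\rangle_a$ vanish. So the integrand is
$$\langle u,\bar Hu\rangle_a+2\langle u,\bar Hw\rangle_a+\sum_{i\ne j}\bar H_{ij}e_{ij}.$$
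The sum of the first two terms is at least $\frac12\langle u,\bar Hu\rangle_a-2\|w\|_a^2$. Moreover $\|Df\|_a^2\le\|u\|_a^2+\|w\|_a^2$. Hence
$$\mathcal T\ge\frac m4\mathcal N-3\int\|w\|_a^2\,d\bar\pi-\int\sum_{i\ne j}|\bar H_{ij}e_{ij}|\,d\bar\pi. \tag{5.1}$$

**Step 2: the commutators.** Fix $i\ne j$, fix $v$, and condition on all coordinates other than $x_i,x_j$. Let $E_{ij}$ denote expectation on the resulting square. Since $|H_{ij}|\le1$, the density on the square is within a factor $e^{s^2}$ of the product of its marginals.

Let $\rho_{ij}=\|E_iE_j-E_{ij}\|$ be the maximal correlation of $x_i$ and $x_j$ on the square. If $g=g(x_j)$ has mean $0$ and variance $1$, then (F1) gives
$$|\partial_iE_jg|^2=|\operatorname{Cov}_j(g,y_i)|^2\lesssim s^2E_jH_{ij}^2 .$$
Applying (F1) to the marginal of $x_i$, we obtain
$$\rho_{ij}^2\lesssim s^4E_{ij}H_{ij}^2\lesssim s^4E_i\theta_{ij},\qquad\theta_{ij}:=E_jH_{ij}^2 .$$
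In particular $\rho_{ij}\le\frac12$. On the square it follows that
$$\|f-E_{ij}f\|\le2\|f-E_iE_jf\|\le2(\|Q_if\|+\|Q_jf\|).$$
The commutator $E_iE_j-E_jE_i$ has norm at most $2\rho_{ij}$, and its range is orthogonal to constants. Therefore
$$|e_{ij}|\lesssim\|\rho_{ij}D_jf\|_a\big(\|Q_if\|_a+\|Q_jf\|_a\big).$$

For $0\le\theta\le1$, writing $g=E_ig+Q_ig$ twice shows that
$$\int(E_i\theta)g^2dp_a\le4\int\theta g^2dp_a+6\int(Q_ig)^2dp_a .$$
Also $\sum_i\theta_{ij}\le1$ for each $j$. Thus
$$\sum_{i\ne j}\|\rho_{ij}D_jf\|_a^2\lesssim s^4\Big(\|Df\|_a^2+\sum_{i,j}\|Q_iD_jf\|_a^2\Big).$$
The rows and columns of $\bar H$ have norm at most $1$. By Cauchy–Schwarz and (4.4), the last integral in (5.1) is at most
$$Cs^2\sqrt{\mathcal M(\mathcal N+\mathcal S)}\le\varepsilon\mathcal M+Cs^4\varepsilon^{-1}(\mathcal N+\mathcal S).$$

**Step 3: coordinates $j\notin J$.** Here $w_j=D_jf$, and throughout the cube
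$$1\le\frac{2|y_j|}\varepsilon+\frac{4(y_j-\bar y_j)^2}{\varepsilon^2}.$$
Apply Lemma 4 with $\ell=y_j$ and $g=D_jf$, and then (4.4). These coordinates contribute at most $2\mathcal D/\varepsilon+C(s/\varepsilon)^2(\mathcal N+\mathcal S)$ to $\int\|w\|_a^2d\bar\pi$.

**Step 4: coordinates $j\in J$.** Here $w_j=E_jD_jf$. For $0<\beta\le s$,
$$E_j\frac1{|y_j|+\beta}\le\frac{C\log(2s/\beta)}{ms}.$$
This is clear if $|y_j|\ge s$ on the whole segment. Otherwise $|y_j|\le2s$ on the segment, so the conditional density is $O(1/s)$, and the bound follows from $\partial_jy_j\ge m$.

By Cauchy–Schwarz, these coordinates contribute at most
$$\frac{C\log(2s/\beta)}{ms}(\mathcal D+\beta\mathcal N).$$
Take $\beta=c'm^3s$, with $c'$ small enough that the coefficient of $\mathcal N$ is at most $m/24$. Substituting Steps 2–4 into (5.1) proves the proposition. ∎

## 6. The smoothing estimate

Let $0<\gamma\le1$. Refreshment alone gives
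$$\int_0^\infty\mathcal N(P_tf)\,dt\le\frac{\|f\|^2}{4\gamma}. \tag{6.1}$$
We now improve this bound after a short initial time. For a small universal $c_0$, call a pair $(s,b)$ *admissible* if
$$b\ge1,\qquad0<s\le c_0\gamma b^2,\qquad s^2b^3\le c_0\gamma m^3. \tag{6.2}$$
Admissibility implies $s^2\le c_0m$ and $b\le1/s$.

**Proposition 7.** *If $(s,b)$ is admissible, then for all $f\in L^2(\mu)$,*
$$\int_{C/b}^\infty\mathcal N(P_tf)\,dt\lesssim K\|f\|^2,\qquad K=\frac{\log(2\kappa)}{m^2s}.$$

*Proof.* By density we may take $f$ regular. In Steps 1–3, $f$ stands for the solution at time $t$.

**Step 1: the first energy.** Let $\phi(r)=\max(-1,\min(r,1))$ and
$$\mathcal E_1=\sum_i\int\big\langle\big(2+v_i\phi(\bar y_i/\varepsilon)\big)Q_if,\,Q_if\big\rangle_a\,\bar\pi(da).$$
Use (4.2), and apply (2.1) for fixed $\xi$ and $h$ with
$$g=\delta_{ih}f,\qquad w=k\,\big(2+v_i\phi(\bar y_i(x-\xi)/\varepsilon)\big).$$
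We have $k\le w\le3k$ and
$$L^*w\le-\frac k\varepsilon1_{i\in J}\,v_i(\bar Hv)_i-w\,v\cdot\nabla\log k+2(|y_i|+\gamma)k .$$
The first term yields $-\mathcal T/\varepsilon$. By (2.2) and (4.3), the other two yield at most $C(\mathcal M+\mathcal Y+s^2\mathcal S)$.

Since $\lambda_j\ge\gamma$, the middle term of (2.1) yields at most $-c\gamma\mathcal S$, by (4.4). The source term is bounded by Lemma 5. Altogether,
$$\dot{\mathcal E}_1\le-\frac{\mathcal T}\varepsilon-c\gamma\mathcal S+C\big(\mathcal M+\mathcal Y+s^2(\mathcal N+\mathcal S)\big). \tag{6.3}$$

**Step 2: the second energy.** To control $\mathcal M$ and $\mathcal Y$, we compare two points with opposite $i$-th velocities. Let
$$g=g_{ih}=f(x,v)|_{v_i=1}-f(x',v)|_{v_i=-1},$$
$$\alpha=\alpha_i(x)=\min(b+|y_i(x)|,\,1/s),\qquad\chi(h)=1-\frac h{2s},$$
and define
$$\mathcal E_2=\sum_i\int_0^{2s}\!\!\int g^2\,\chi\,\alpha\,\omega_{ih}\,d\mu\,dh .$$
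We claim that
$$\dot{\mathcal E}_2\le-c(b\mathcal M+\mathcal Y)+C(b\mathcal N+\mathcal D+s^2\mathcal S). \tag{6.4}$$

Let $L^{(i)}$ be $L$ without its $i$-th terms. Put $\lambda=(y_i(x))_++\gamma$ and $\lambda'=(-y_i(x'))_++\gamma$. Then
$$\partial_tg=(\partial_i-2\partial_h)g-2\big(\lambda D_if(x)+\lambda'D_if(x')\big)+L^{(i)}g-\tilde R,$$
where $\tilde R$ is $R_{ih}$ without its $i$-th term, evaluated at $v_i=-1$. We treat the four terms in order.

*Transport.* Integrate by parts in $x_i$ and $h$. The boundary terms at $h=0$ sum to
$$8\sum_i\int\alpha_i(D_if)^2d\mu\le8(b\mathcal N+\mathcal D).$$
In the interior, the coefficient of $g^2\omega_{ih}$ is
$$-\alpha/s-\chi\,\partial_i\alpha-\chi\alpha\sigma,\qquad\sigma=(\partial_i-2\partial_h)\log\min(\pi(x),\pi(x')).$$
If $U(x')>U(x)$, then $\sigma=y_i(x')$, which is positive by convexity. If $U(x')<U(x)$, then $\sigma=-y_i(x)>0$. In both cases $\sigma\ge|y_i(x)|-2s$. Also $|\partial_i\alpha|\le1\le\alpha$.

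*Flips of $v_i$.* Since $\lambda+\lambda'\le2|y_i|+4$,
$$4|g|\,\big|\lambda D_if(x)+\lambda'D_if(x')\big|\le\Big(\frac{|y_i|}2+1\Big)g^2+16\big(\lambda D_if(x)^2+\lambda'D_if(x')^2\big).$$
Because $\alpha\le1/s$, the last term contributes at most $C\mathcal D$ in total.

*Other coordinates.* We have $|\nabla\log(\alpha\omega_{ih})|\le1/b+2s\le3/b$. By (2.1) and (2.2), the contribution is at most the integral against $\chi\alpha\omega_{ih}$ of
$$\frac3b\big(g^2+2|g||Dg|\big)-4\gamma|Dg|^2\le C\Big(1+\frac1{\gamma b^2}\Big)g^2 .$$

*Source.* We have $2\alpha|g\tilde R|\le\alpha g^2/(4s)+4\tilde R^2$. By Lemma 5 at scale $2s$ and (4.1), the second term contributes at most $Cs^3(\mathcal N+\mathcal S)$.

For small $c_0$, (6.2) shows that the total coefficient of $g^2\omega_{ih}$ is at most
$$-\frac\alpha{2s}-\frac{\chi\alpha|y_i|}2 .$$
This is negative, and for $h\le s$ it is at most $-(b+|y_i|)/(4s)$.

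Finally, $\delta_{ih}f$ equals $2D_if(x')-g$ when $v_i=1$, and $2D_if(x)-g$ when $v_i=-1$. Hence
$$b\mathcal M+\mathcal Y\lesssim[(b+|y_i|)g_{ih}^2]_s+b\mathcal N+\mathcal D,$$
which proves (6.4). The same relation and (4.1) give $\mathcal E_2\lesssim\mathcal M+\mathcal N$.

**Step 3: combining the energies.** Let $\mathcal E=\mathcal E_1+A\mathcal E_2$, with $A$ a large universal constant. Then $0\le\mathcal E\lesssim\mathcal M+\mathcal N$. For $s\le\varepsilon\le1$, (6.3), (6.4) and Proposition 6 give
$$\dot{\mathcal E}\le-b\mathcal M-\Big(\frac m{8\varepsilon}-C_1b\Big)\mathcal N-c\gamma\mathcal S+C\frac{s^2}{\varepsilon^3}(\mathcal N+\mathcal S)+C\frac{\log(2\kappa)}{\varepsilon ms}\mathcal D .$$
Choose $\varepsilon$ so that $m/(8\varepsilon)=(C_1+2)b$. By (6.2), $s^2/\varepsilon^3\lesssim c_0\gamma$. So for small $c_0$ we have $s\le\varepsilon$, and the term in $\mathcal N+\mathcal S$ is absorbed. This leaves
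$$\dot{\mathcal E}\le-b(\mathcal M+\mathcal N)+CbK\mathcal D .$$

Now let $f$ denote the initial datum, with $\|f\|=1$, and put $\Phi_s(t)=(\mathcal M_s+\mathcal N)(P_tf)$. Since $\int_0^\infty\mathcal D(P_tf)dt\le\frac12$, for every $t\ge0$ we have
$$\int_t^\infty\Phi_s(r)\,dr\le C_2\big(\Phi_s(t)/b+K\big). \tag{6.5}$$

**Step 4: removing the initial energy.** The pairs $(s_n,b_n)=(4^{-n}s,2^nb)$ are all admissible, and $\Phi_{s_n}\le16\Phi_{s_{n+1}}$ by (4.1). By (6.5) for the $n$-th pair, for every $t$ there is $t'\in[t,t+256C_2/b_n]$ with
$$\Phi_{s_n}(t')\le\tfrac1{16}\Phi_{s_{n+1}}(t)+8^nbK .$$
Start at time $0$, where $\Phi_{s_N}(0)\le5d$, and apply this for $n=N-1,\dots,0$. We obtain a time $t_*\le512C_2/b$ with
$$\Phi_s(t_*)\le5d\cdot16^{-N}+2bK .$$
Take $N$ large and apply (6.5) at $t_*$. ∎

## 7. Proof of Theorem 1

We work on the complex space $L_0^2(\mu)$ of mean-zero functions. Proposition 7 extends to it by taking real and imaginary parts. Fix $z$ with $\operatorname{Re}z>0$, and let $R_\gamma=(z-L_\gamma)^{-1}$.

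The following lemma is a resolvent form of the known bounds with refreshment [1, 10, 14].

**Lemma 8.** *For $0<\gamma\le1$, we have $\|R_\gamma\|\lesssim1/\gamma+1/m$.*

*Proof.* Let $\vartheta=\operatorname{Im}z$, let $f$ be in the domain, and put $r=(i\vartheta-L)f$. Dissipativity gives $\|r\|\le\|(z-L)f\|$ and $\mathcal D(f)\le\|r\|\|f\|$. The velocity average $\bar f$ of $f$ satisfies
$$\|f-\bar f\|^2\le\mathcal N(f)\le\mathcal D(f)/(2\gamma).$$

Let $w$ be a $C_c^\infty(\mathbb R^d)$ function minus its mean. Put $G=\vartheta^2w-\Delta w+y\cdot\nabla w$ and $g=i\vartheta w-v\cdot\nabla w$. A direct computation gives
$$(i\vartheta-L)^*g=G+2i\vartheta\,v\cdot\nabla w-\sum_{j\ne k}v_jv_k\partial_{jk}w-\sum_j(|y_j|+2\gamma)v_j\partial_jw. \tag{7.1}$$
Bochner's identity and the Poincaré inequality for $\pi$ give
$$2\vartheta^2\|\nabla w\|^2+\|\nabla^2w\|^2+m\|\nabla w\|^2\le\|G\|^2,\qquad\|g\|^2\le\|G\|^2/m,$$
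where $\nabla^2w$ carries the Hilbert–Schmidt norm. Integration by parts gives $\|y_j\varphi\|^2\le2\|\varphi\|^2+4\|\partial_j\varphi\|^2$. Hence
$$\sum_j\int(|y_j|+2\gamma)|\partial_jw|^2d\pi\lesssim\|G\|^2/m .$$

Pair (7.1) with $f$. The second and third terms on the right see only $f-\bar f$, and the last sees only the functions $D_jf$. Thus
$$|\langle\bar f,G\rangle|\lesssim\Big(\|r\|/\sqrt m+\|f-\bar f\|+\sqrt{\mathcal D(f)/m}\Big)\|G\| .$$
The functions $G$ are dense in $L_0^2(\pi)$, because $-\Delta+y\cdot\nabla$ is essentially self-adjoint on $C_c^\infty$ and has a spectral gap. So
$$\|f\|^2\lesssim\|r\|^2/m+(1/\gamma+1/m)\|r\|\|f\|,$$
which proves the lemma. ∎

Now let $0<\gamma\le m^{21/2}$, and put
$$\varrho(\gamma)=(\gamma/m^{21/2})^{1/7},\qquad b=(m^3/\gamma)^{1/7},\qquad s=c_0\gamma b^2 .$$
The pair $(s,b)$ is admissible. With $\tau=C/b$ and $K$ as in Proposition 7,
$$\tau\lesssim\varrho(\gamma),\qquad\gamma K\lesssim\log(2\kappa)\,\gamma^{2/7}m^{-20/7}\lesssim\varrho(\gamma)^2\le\varrho(\gamma).$$

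Let $f=R_\gamma r$ with $r\ne0$. For every $t$,
$$f=\int_0^te^{-zu}P_ur\,du+e^{-zt}P_tf .$$
Apply $D$ and average over $t\in[\tau,\tau+T]$. Using (6.1) on $[0,\tau]$ and Proposition 7 afterwards, we get
$$\|Df\|\lesssim\sqrt{\tau/\gamma}\,\|r\|+\sqrt{TK}\,\|r\|+\sqrt{K/T}\,\|f\| .$$
Choose $T=\|f\|/\|r\|$, and write $A(\gamma)=1+\|R_\gamma\|$. Then
$$\gamma\|DR_\gamma\|^2\lesssim\tau+\gamma K\|R_\gamma\|\lesssim\varrho(\gamma)A(\gamma). \tag{7.2}$$
By velocity reversal, the same bound holds for $DR_\gamma^*$.

For $\gamma/2\le\gamma'\le\gamma$, the resolvent identity reads
$$R_{\gamma'}-R_\gamma=2(\gamma-\gamma')R_{\gamma'}D^*DR_\gamma .$$
By (7.2),
$$|A(\gamma')-A(\gamma)|\le C\varrho(\gamma)\sqrt{A(\gamma)A(\gamma')}.$$
Let $\gamma_0=cm^{21/2}$ with $c$ small. For $\gamma\le\gamma_0$ it follows that
$$A(\gamma')\le(1+C\varrho(\gamma))A(\gamma).$$
The series $\sum_n\varrho(2^{-n}\gamma_0)$ is bounded by a universal constant. Therefore, by Lemma 8,
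$$A(\gamma)\lesssim A(\gamma_0)\lesssim m^{-21/2}\qquad(0<\gamma\le\gamma_0).$$

For fixed $d$ and $z$, we have $R_\gamma\to R_0$ in norm as $\gamma\to0$, because $D$ is bounded. So the bound also holds at $\gamma=0$. For $\gamma_0\le\gamma\le1$ it follows directly from Lemma 8.

Letting $\operatorname{Re}z\downarrow0$ gives $\|(i\vartheta-L_\gamma)f\|\ge cm^{21/2}\|f\|$ on $L^2_0(\mu)$, for all real $\vartheta$ and all $\gamma\in[0,1]$. Now apply (F4). Undoing the scaling gives the rate $c\sqrt M\kappa^{-21/2}=c\sqrt m\,\kappa^{-10}$. ∎

## 8. The empirical measure

For bounded $F$, let
$$P_t^Ff(z)=\mathbb E_z\big[e^{\int_0^tF(Z_r)dr}f(Z_t)\big],$$
and let $\Lambda(F)\ge-\|F\|_\infty$ be the growth bound of this semigroup on $L^2(\mu)$.

### Proof of Theorem 2

In this proof, constants may depend on $d$, $U$, $\gamma$ and $F$.

**Exponential tightness.** We use a variant of the Lyapunov function of [6]. With $\phi$ as in Section 6, let
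$$u=\exp\Big(U/2+\sum_i\phi(v_iy_i)\Big).$$
Since $\frac12+e^{-2}-1<-\frac13$,
$$Lu/u\le-\tfrac13\sum_i|y_i|+C(1+\|H\|)\le C-|y|/4 .$$
Hence
$$\mathbb E_z\Big[u(Z_t)\exp\Big(\tfrac14\int_0^t|y(X_r)|\,dr\Big)\Big]\le e^{Ct}u(z). \tag{8.1}$$
Because $\inf u>0$ and $|y|\to\infty$, the laws of $\eta_t$ are exponentially tight.

**Quasi-compactness.** Fix $F\in C_b$. Let $G$ be the event that, during $[0,t]$, the position stays in the ball of radius $2t$, every velocity coordinate flips, and there are at most $N$ flips. Split $P_t^F=K_1+K_2$ according to $G$ and its complement.

For each ordered list of flipped coordinates occurring in $G$, the flip times have a bounded density. The position $X_t$ is an affine function of these times. This function has rank $d$, since its derivative with respect to a flip time of coordinate $i$ is $\pm2e_i$. So $K_1$ has a bounded, compactly supported density, and it is compact on $L^2(\mu)$.

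If the path leaves the ball, or if some coordinate never flips, then $|X_r|\ge t/4$ for at least half of the times $r\le t$. By (8.1), these paths contribute at most
$$\exp\Big(Ct-\frac t8\inf_{|x|\ge t/4}|y(x)|\Big)\,u$$
to $K_2u$. The contribution of paths inside the ball with more than $N$ flips tends to zero uniformly as $N\to\infty$. So for any $\epsilon>0$, taking $t$ and then $N$ large gives
$$K_2u\le\epsilon e^{-t\|F\|_\infty}u. \tag{8.2}$$

Reversing time and velocity preserves both the stationary process and the event $G$. Also $u(x,-v)/u(x,v)$ is bounded above and below. So we can arrange (8.2) for $K_2^*$ as well. Schur's test then gives $\|K_2\|\le\epsilon e^{t\Lambda(F)}$.

Thus the semigroup $e^{-t\Lambda(F)}P_t^F$ is quasi-compact. It is positive, and it is irreducible because $\mu$ is ergodic. By the Perron–Frobenius theorem for such semigroups [11, Section VI.3], $\Lambda(F)$ is an isolated, algebraically simple eigenvalue of $L+F$. Moreover $e^{-t\Lambda(F)}P_t^F$ converges in norm to a rank-one projection with strictly positive left and right eigenfunctions. By analytic perturbation of a simple eigenvalue, $\Lambda$ is Gateaux differentiable on $C_b$.

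**Arbitrary starting points.** We have
$$(P_t^F)^n1=K_2^n1+\sum_{k<n}K_2^kK_1(P_t^F)^{n-k-1}1 .$$
Together with (8.2) and $|K_1f|\le C\|f\|_{L^2}$, this gives $P_r^F1\le Ce^{r\Lambda(F)}u$ everywhere.

For a given $z$, (8.2) with small $\epsilon$ shows that $\mathbb P_z(G)>0$. Then
$$P_{t+r}^F1(z)\ge K_1P_r^F1(z)\ge c_ze^{r\Lambda(F)}$$
for large $r$. Hence $t^{-1}\log P_t^F1(z)\to\Lambda(F)$ for every $z$.

An exponentially tight family whose limiting cumulant functional is finite and Gateaux differentiable satisfies the LDP, with the Legendre transform as its good rate function [9, Corollary 4.6.14]. So the LDP holds with
$$\Lambda^*(\nu)=\sup_{F\in C_b}\big(\nu F-\Lambda(F)\big).$$

**Identification of the rate.** For $g$ as in the theorem, $F=-Lg/g$ satisfies $P_t^Fg=g$, so $\Lambda(F)=0$. This gives $\Lambda^*\ge I$.

Conversely, let $F\in C_b$ and $a>\Lambda(F)$. The function $g_T=\int_0^Te^{-at}P_t^F1\,dt$ is allowed in the definition of $I$, and
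$$(L+F-a)g_T=e^{-aT}P_T^F1-1 .$$
The ratio $e^{-aT}P_T^F1/g_T$ is uniformly bounded for $T\ge1$ and tends to $0$ pointwise. By dominated convergence, $I(\nu)\ge\nu F-a$. Hence $I=\Lambda^*$. ∎

### Proof of Theorem 3

We follow the method of Birrell and Rey-Bellet [8]. Write $f_0=f-\mu f$, and define
$$\langle f,g\rangle_*=\langle f,g\rangle+\lambda_*\int_0^\infty\langle P_tf_0,P_tg_0\rangle\,dt .$$
By Theorem 1, the associated norm is equivalent to the $L^2$ norm with universal constants. We have
$$\langle Lf,f\rangle_*\le-\tfrac{\lambda_*}2\|f_0\|^2,\qquad\langle Ff,f\rangle_*\le C\big(\sigma|\mu f|\,\|f_0\|+B\|f_0\|^2\big).$$
For $0\le\theta\le c\lambda_*/B$, it follows that $\langle(L+\theta F)f,f\rangle_*\le C\theta^2\sigma^2\lambda_*^{-1}\langle f,f\rangle_*$. Hence
$$\|P_t^{\theta F}\|\le C\exp(C\theta^2\sigma^2t/\lambda_*). \tag{8.3}$$
Chernoff's bound with $\theta=c\lambda_*r/(\sigma^2+Br)$, applied to $\pm F$, gives the first assertion.

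For the second, let $h^2=\int(\sqrt{d\nu}-\sqrt{d\mu})^2$. Let $F$ be $(\sqrt{d\nu}-\sqrt{d\mu})/(\sqrt{d\nu}+\sqrt{d\mu})$ minus its $\mu$-mean. Then $|F|\le2$, $\nu F=h^2$ and $\mu(F^2)\le h^2$. Approximate $F$ in $L^2(\nu+\mu)$ by uniformly bounded, centred, continuous functions. By (8.3) and $I=\Lambda^*$,
$$I(\nu)\ge\theta h^2-C\theta^2h^2/\lambda_* .$$
Take $\theta=c\lambda_*$ with $c$ small. ∎
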